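\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[The gaps between consecutive Hilbert numbers]{A note on the gaps between consecutive Hilbert numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH(n)$ denote the supremum of the number of limit cycles of the planar polynomial vector fields of degree $n$. Gasull and Santana proved that $\cH(n+1)\geqslant\cH(n)+1$. We show that the summand $1$ can be replaced by the number of limit cycles of any Li\'enard system of degree $n+1$. We deduce that it can be replaced by $n$ for every $n$ and, using the recent disproof of the real $\tau$-conjecture, by any fixed power of $n$ for every large $n$. We also prove that $\cH$ is superadditive.
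\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $\cX^n$, $n\in\N=\{1,2,\dots\}$, be the space of real systems
\[
\dot x=P(x,y),\quad \dot y=Q(x,y),
\]
where $P$ and $Q$ are polynomials of degree at most $n$, with the topology of the coefficients. We identify such a system with the vector field $X=(P,Q)$, and we write $\pi(X)$ for its number of \emph{limit cycles}, that is, of isolated periodic orbits. The second part of Hilbert's $16$th problem concerns the \emph{Hilbert numbers}
\[
\cH(n)=\sup\{\pi(X)\colon X\in\cX^n\}.
\]

Their finiteness has recently been announced in \cite{OAI}. We do not use it, and our inequalities are understood in $\mathbb{Z}_{\geqslant0}\cup\{\infty\}$. As for lower bounds, the order $n^2\ln n$ of Christopher and Lloyd \cite{CL} was raised to $n^2\ln^2n$ by Qin and Sun \cite{QS}, to $n^{2.22}$ by Liu, Qin and Sun \cite{LQS}, and to $n^4$ by Lundberg \cite{Lun}.

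A lower bound for $\cH(n)$, however large, does not tell how much is gained in passing from a given degree to the next. For this one must add limit cycles to an extremal vector field about which almost nothing is known. Gasull and Santana \cite{GS} managed to add one, proving that
\begin{equation}\label{GS1}
\cH(n+1)\geqslant\cH(n)+1.
\end{equation}
In \cite{GS2} they also obtained
\begin{equation}\label{GS2}
\cH(n+m)\geqslant\cH(n)+\frac{(m-1)(m-2)}{2}+\frac{1+(-1)^m}{2}.
\end{equation}
Other recurrences, such as $\cH(mn+m-1)\geqslant m^2\cH(n)$ \cite{CL,EKM}, multiply the degree. To our knowledge, \eqref{GS1} is the best available relation between consecutive Hilbert numbers.

Let $\cL(n)$ be the supremum of the number of limit cycles of the (generalized) \emph{Li\'enard systems} of degree at most $n$,
\begin{equation}\label{Lie}
\dot x=y-F(x),\quad \dot y=-g(x),\qquad \deg F\leqslant n,\quad \deg g\leqslant n.
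\end{equation}
Our first main result says that one extra degree leaves room for all the limit cycles of such a system, in addition to the old ones.

\begin{theorem}\label{Main1}
Let $n,m\in\N$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\cH(n+1)\geqslant\cH(n)+\cL(n+1)\geqslant\cH(n)+n$.
\item $\cH(n+m)\geqslant\cH(n)+\bigl(1+\lfloor n/(m+1)\rfloor\bigr)\cH(m)\geqslant\cH(n)+\cH(m)$.
\end{enumerate}
\end{theorem}

Statement $(a)$ contains \eqref{GS1}, while $(b)$ replaces the quadratic summand of \eqref{GS2} by a multiple of $\cH(m)$. Our second main result shows that the gaps eventually exceed every power of the degree.

\begin{theorem}\label{Main2}
For each $q>0$ there is $n_q\in\N$ such that
\[
\cH(n+1)\geqslant\cH(n)+n^q\quad\text{for every } n\geqslant n_q.
\]
\end{theorem}

Smale \cite[Problem 13]{Smale} asked whether $\cH(n)$ is bounded by a power of $n$. By Theorem~\ref{Main2}, such a bound fails even for the number of limit cycles gained in a single step, and along every infinite sequence of degrees.

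The proof of Theorem~\ref{Main1} uses only classical tools. The proof of Theorem~\ref{Main2} also uses one recent result on polynomials in one variable, which we quote without proof. Koiran's \emph{real $\tau$-conjecture} \cite{Koi} asserted that the number of distinct real roots of a nonzero polynomial
\begin{equation}\label{sps}
f=\sum_{i=1}^k\prod_{j=1}^r f_{ij},\qquad f_{ij}\in\R[x]\text{ with at most $t$ monomials},
\end{equation}
is bounded by a polynomial in $krt$. It is disproved in the preprint \cite{Tau}. We state this as follows.

\begin{theorem}[{\cite[Theorem 1.1 and Section 5.1]{Tau}}]\label{Ttau}
For each $C\in\N$ there are $k,r,t\in\N$ and a nonzero polynomial of the form \eqref{sps} with more than $(2krt)^C$ distinct real roots.
\end{theorem}

Two earlier ideas play a role. Our way of joining two vector fields is in the spirit of Viro's gluing, adapted to limit cycles by Itenberg and Shustin \cite{IS}. The point here is that one of the two pieces is arbitrary. From Liu, Qin and Sun \cite{LQS} we take the scheme of realizing compositions of power maps as return maps near a polycycle, and of multiplying their fixed points by conjugating power flows and iterating a fixed template. Their vector fields are not of the form \eqref{Lie} and their template is a particular sum of exponentials. We construct a Li\'enard polycycle, and we allow any polynomial \eqref{sps} as template.

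Section~\ref{Sec2} deals with limit cycles of Li\'enard systems and Section~\ref{Sec3} with compositions of power maps. Section~\ref{Sec4} contains the gluing construction and the proofs of Theorems~\ref{Main1} and~\ref{Main2}. We close with some remarks in Section~\ref{Sec5}.

\section{Li\'enard systems}\label{Sec2}

Replacing $y$ by $y+F(x)$ turns \eqref{Lie} into
\begin{equation}\label{Lie2}
\dot x=y,\quad \dot y=-g(x)-F'(x)y,
\end{equation}
and we use both forms.

We say that a function on an interval \emph{changes sign $N$ times} if it takes nonzero values of alternating signs at some $N+1$ increasing points. This property survives small perturbations, and sign changes on disjoint intervals add up. If the function is analytic, then it has at least $N$ zeros of odd order.

Let $\pi_o(X)$ be the number of limit cycles of $X$ of odd multiplicity. Applying the above to displacement maps, we see that these cycles \emph{persist}. More precisely, if $N<\infty$ of them lie in the interior of a compact disk, then every analytic vector field that is $C^1$-close enough to $X$ on the disk has at least $N$ such cycles in it. The following lemma repeats the rotation argument of \cite{GS}, noting that it can be carried out inside the Li\'enard family.

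\begin{lemma}\label{L1}
Let $N\geqslant0$ be an integer. If $N\leqslant\cH(n)$, then there is $X\in\cX^n$ with $\pi_o(X)\geqslant N$. If $N\leqslant\cL(n)$, then $X$ can be taken of the form \eqref{Lie}.
\end{lemma}

\begin{proof}
Take $X=(P,Q)$ with at least $N$ limit cycles, written as \eqref{Lie2} in the second case, and select $N$ of them. Consider $X+\tau V$, where $V=(-Q,P)$ in the first case and $V=(0,y)$ in the second. This family stays in the required class, and $X\wedge V$ equals $P^2+Q^2$ or $y^2$, respectively.

Let $D(s,\tau)$ be the displacement map near a selected cycle, located at $s=0$ and with period $T$. By \cite[Lemma 2]{Per}, $\partial_\tau D(0,0)$ is a nonzero multiple of
\[
\int_0^Te^{-\int_0^t\operatorname{div}X}\,(X\wedge V)\,dt>0,
\]
where the integrals are taken along the cycle. If the multiplicity is even, then $D(\pm s_0,0)$ have the same sign for a small $s_0>0$. For small $\tau$ of one definite sign, $D(0,\tau)$ has the opposite sign, and two cycles of odd multiplicity appear. Choose the sign of $\tau$ that works for at least half of the selected cycles of even multiplicity. Since those of odd multiplicity persist, $\pi_o(X+\tau V)\geqslant N$.
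\end{proof}

Next we record an elementary bound, valid in every degree.

\begin{proposition}\label{P1}
$\cL(n+1)\geqslant n$ for every $n\in\N$.
\end{proposition}

\begin{proof}
Let $G(x)=x^{n+2}/(n+2)-x$ and consider $\dot x=y-\varepsilon F(x)$, $\dot y=-G'(x)$, with $\deg F\leqslant n+1$. Since $x=1$ is a nondegenerate minimum of $G$, there is a local analytic coordinate $x=\chi(\xi)$ with $\chi(0)=1$ and $G(\chi(\xi))=G(1)+\xi^2/2$. For $\varepsilon=0$ the small circles $\xi^2+y^2=\rho^2$ are periodic orbits. The displacement map, measured with the energy, is $\pm\varepsilon M_F(\rho)+O(\varepsilon^2)$, where
\[
M_F(\rho)=\oint F\,dy=\int_0^{2\pi}F\bigl(\chi(\rho\cos\theta)\bigr)\rho\cos\theta\,d\theta.
\]

Suppose $M_F\equiv0$. Expanding in $\rho$ we see that $F\circ\chi$ is even. Hence the polynomial $(F(x_1)-F(x_2))/(x_1-x_2)$, of degree at most $n$, vanishes at the infinitely many points $(\chi(\xi),\chi(-\xi))$, $\xi\neq0$, of the curve
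\[
x_1^{n+1}+x_1^nx_2+\dots+x_2^{n+1}=n+2.
\]
The left-hand side has no repeated factors. Thus this curve of degree $n+1$ is smooth in $\mathbb{CP}^2$ and so it is irreducible. By B\'ezout's theorem the polynomial is zero, that is, $F$ is constant.

Therefore $M_x,\dots,M_{x^{n+1}}$ are linearly independent on a small interval $(0,\rho_0)$. Hence there are $n+1$ points of this interval at which the values of $M_F$ can be prescribed. Prescribing alternating signs, we get $n$ limit cycles for small $\varepsilon\neq0$.
\end{proof}

Borrowing the terminology of \cite{LQS}, we call \emph{word of length $\ell$} a composition $W=w_\ell\circ\dots\circ w_1$ with
\[
w_j(s)=c_j+d_js^{\lambda_j},\qquad c_j\in\R,\quad d_j,\lambda_j>0,\quad \lambda_1\cdots\lambda_\ell=1.
\]
The word is defined at $s$ if each $w_j$ receives a positive argument. We now show that every word is a limit of return maps of Li\'enard systems whose degree is linear in its length.

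\begin{proposition}\label{P2}
Let $W$ be a word of length $\ell$, defined on a compact interval $I$. If $W-\id$ changes sign $N$ times on $I$, then $\cL(6\ell+9)\geqslant N$.
\end{proposition}

The proof uses two standard facts about a smooth family $X_\mu$ of planar vector fields.
\begin{enumerate}[label=(\Roman*)]
\item (Melnikov's formula, see \cite[Section 6.1]{Chi}.) Suppose that $X_{\mu_0}$ has a connection between two hyperbolic saddles. The splitting of the two separatrices on a transversal is smooth in $\mu$. Its differential at $\mu_0$ is a nonzero multiple of the convergent integral $\int_{-\infty}^{\infty}e^{-\int_0^t\operatorname{div}X_{\mu_0}}(X_{\mu_0}\wedge\partial_\mu X_\mu|_{\mu_0})\,dt$ along the connection.
\item (Dulac map, see \cite{Mou,MV}.) Consider a hyperbolic saddle with \emph{ratio} $\lambda(\mu)$, that is, the modulus of the negative eigenvalue divided by the positive one. Take a transversal to a stable separatrix and a transversal to an unstable one, each parametrized by the distance to the separatrix. The transition between them is $s\mapsto s^{\lambda(\mu)}(K+o(1))$ as $(s,\mu)\to(0^+,\mu_0)$, for a constant $K>0$.
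\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{P2}]
\emph{Step 1: a chain of saddles.} Let $p$ be the Chebyshev polynomial of degree $\ell+2$ and let $x_0<\dots<x_{\ell+1}$ be its zeros. The Hermite--Fej\'er polynomials
\[
h_j(x)=(1-x_jx)\left(\frac{p(x)}{(\ell+2)(x-x_j)}\right)^2
\]
are nonnegative on $[-1,1]$ and satisfy $h_j(x_i)=\delta_{ij}$ and $\sum_jh_j=1$, see \cite[Section 1.4]{Riv}. Hence, given $\alpha_0,\dots,\alpha_{\ell+1}\in(0,1)$, the polynomial $\alpha=\sum_j\alpha_jh_j$ has degree at most $2\ell+3$ and satisfies $\alpha(x_j)=\alpha_j$ and $0<\alpha<1$ on $[-1,1]$.

Put $A=\alpha p$ and $B=(\alpha-1)p$. For polynomials $\varphi(x)$, $\psi(x)$ of degree at most $\ell$, consider
\begin{equation}\label{host}
\begin{aligned}
\dot x&=y,\\
\dot y&=\alpha(1-\alpha)pp'+\bigl(\alpha'p+(2\alpha-1)p'\bigr)y+p\bigl((y-B)\varphi+(y-A)\psi\bigr).
\end{aligned}
\end{equation}
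This is a system \eqref{Lie2} with $\deg F\leqslant3\ell+5$ and $\deg g\leqslant6\ell+9$.

The last summand of $\dot y$ vanishes to second order at $S_j=(x_j,0)$. So, for all $\varphi$ and $\psi$, the point $S_j$ is a hyperbolic saddle with eigenvalues $\alpha_jp'(x_j)$ and $(\alpha_j-1)p'(x_j)$. Its ratio is $(1-\alpha_j)/\alpha_j$ or the inverse of this number, according to the sign of $p'(x_j)$. We choose the $\alpha_j$ so that the ratios of $S_0,S_1,\dots,S_\ell,S_{\ell+1}$ are
\[
\nu,\ \lambda_1,\ \dots,\ \lambda_\ell,\ 1,
\]
where $\nu$ is a parameter close to $1$.

Let $\varphi=\psi=0$. Substitution gives $\dot y=AA'$ on $y=A(x)$ and $\dot y=BB'$ on $y=B(x)$, so both graphs are invariant. On each interval $(x_j,x_{j+1})$, $0\leqslant j\leqslant\ell$, the functions $A$ and $B$ do not vanish and have opposite signs. Thus one graph is a connection $\Gamma_j^+\subset\{y>0\}$ from $S_j$ to $S_{j+1}$, and the other is a connection $\Gamma_j^-\subset\{y<0\}$ from $S_{j+1}$ to $S_j$.

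\emph{Step 2: the connections can be broken independently.} Let $\Sigma_j^\pm$ be a short vertical segment crossing $\Gamma_j^\pm$, oriented away from the $x$-axis. For $(\nu,\varphi,\psi)$ near $(1,0,0)$, the connection $\Gamma_j^\pm$ splits into a stable and an unstable separatrix. On $\Sigma_j^\pm$ we use as coordinate the signed distance to the stable one, and we let $b_j^\pm$ be the coordinate of the unstable one.

We claim that the differential of $(\varphi,\psi)\mapsto b=(b_j^\pm)\in\R^{2\ell+2}$ at $(\nu,\varphi,\psi)=(1,0,0)$ is invertible. In the direction $(\varphi,\psi)$, the wedge product in (I) equals $yp^2\varphi$ on $y=A$ and $-yp^2\psi$ on $y=B$. Moreover, $yp^2$ does not vanish on any connection. If $(\varphi,\psi)$ is in the kernel, then both $\varphi$ and $\psi$ have a zero in each of the $\ell+1$ intervals $(x_j,x_{j+1})$, and so $\varphi=\psi=0$. Since the dimensions agree, the claim follows. Hence we may use $(\nu,b)$, near $(1,0)$, as parameters of \eqref{host}.

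\emph{Step 3: the return map.} We follow the orbits that pass above $S_1,\dots,S_\ell$, turn back on the left of $S_{\ell+1}$, pass below $S_\ell,\dots,S_1$ and turn back on the right of $S_0$. By (II), the transitions are
\[
\begin{array}{lll}
\Sigma_{j-1}^+\to\Sigma_j^+\colon & s\mapsto b_j^++s^{\lambda_j}(K_j^++o(1)), & s>0,\\[3pt]
\Sigma_\ell^+\to\Sigma_\ell^-\colon & s\mapsto b_\ell^--|s|(K_{\ell+1}+o(1)), & s<0,\\[3pt]
\Sigma_j^-\to\Sigma_{j-1}^-\colon & s\mapsto b_{j-1}^-+s^{\lambda_j}(K_j^-+o(1)), & s>0,\\[3pt]
\Sigma_0^-\to\Sigma_0^+\colon & s\mapsto b_0^+-|s|^{\nu}(K_0+o(1)), & s<0.
\end{array}
\]
Here $1\leqslant j\leqslant\ell$, the constants $K$ are positive, and $o(1)$ refers to $(s,\nu,b)\to(0,1,0)$. For small $\delta>0$ define successively
\[
\rho_0^+=\delta,\quad \rho_j^+=\frac{K_j^+}{d_j}(\rho_{j-1}^+)^{\lambda_j},\quad \rho_\ell^-=K_{\ell+1}\rho_\ell^+,\quad \rho_{j-1}^-=K_j^-(\rho_j^-)^{\lambda_j}.
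\]
Each $\rho_j^\pm$ is a positive constant times a positive power of $\delta$. Since $\lambda_1\cdots\lambda_\ell=1$, we have $\rho_0^-=\kappa\delta$ for a constant $\kappa>0$. Take
\[
\nu=1-\frac{\ln(K_0\kappa)}{\ln\delta}.
\]
Then $\nu\to1$ and $K_0(\rho_0^-)^\nu/\rho_0^+=\kappa^{\nu-1}\to1$ as $\delta\to0$. Fix $R>\max_I|W|$ and take $b_j^\pm=\rho_j^\pm\beta_j^\pm$, where
\[
\beta_0^+=R,\quad \beta_\ell^+=c_\ell-R,\quad \beta_\ell^-=2R,\quad \beta_0^-=-2R,
\]
and $\beta_j^+=c_j$, $\beta_j^-=0$ for $0<j<\ell$. Note that $b\to0$.

Divide the coordinate of $\Sigma_j^\pm$ by $\rho_j^\pm$. As $\delta\to0$, the four types of transitions converge, uniformly on compact subsets of the indicated half-lines, to
\[
\beta_j^++d_js^{\lambda_j},\qquad \beta_\ell^-+s,\qquad \beta_{j-1}^-+s^{\lambda_j},\qquad \beta_0^++s.
\]
Under these limit maps a point $s\in I$ of $\Sigma_0^+$ reaches $\Sigma_\ell^+$, $\Sigma_\ell^-$, $\Sigma_0^-$ and $\Sigma_0^+$ at
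\[
W(s)-R<0,\qquad W(s)+R>0,\qquad W(s)-R<0,\qquad W(s),
\]
respectively. For the third value we used $\lambda_1\cdots\lambda_\ell=1$ again. Every transition receives an argument of the required sign.

Hence for small $\delta$ the rescaled return map is defined and analytic on $I$, and it converges uniformly to $W$. Its displacement then changes sign $N$ times, so it has $N$ isolated fixed points. A periodic orbit meets a transversal segment at most once, so these points give $N$ distinct limit cycles.
\end{proof}

\section{Words with many fixed points}\label{Sec3}

In this section we work in the coordinate $u=\ln s$. For $a>0$, the flow of $\dot u=e^{-au}$ is
\[
\phi_a^\tau(u)=\frac1a\ln(e^{au}+a\tau).
\]
A \emph{chain of length $\ell$} is a composition $U=\phi_{a_\ell}^{\tau_\ell}\circ\dots\circ\phi_{a_1}^{\tau_1}$, with $a_j>0$ and $\tau_j\in\R$. It satisfies $U'>0$, and its inverse is a chain of the same length. In the coordinate $s$ it is the word of length $\ell+1$ formed by
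\begin{equation}\label{chainword}
a_1\tau_1+s^{a_1},\quad a_2\tau_2+s^{a_2/a_1},\quad\dots,\quad a_\ell\tau_\ell+s^{a_\ell/a_{\ell-1}},\quad s^{1/a_\ell}.
\end{equation}

Let $J$ be an open interval. Convergence on $J$, and the symbol $o(1)$, will mean that on each compact subset of $J$ the functions are eventually defined and converge uniformly with all their derivatives. Let $\cV_\ell(J)$ be the set of functions $v\in C^\infty(J)$ for which there are chains $U_\varepsilon$ of length $\ell$, one for each small $\varepsilon>0$, such that
\[
U_\varepsilon=\id+\varepsilon\bigl(v+o(1)\bigr)\quad\text{as }\varepsilon\to0.
\]
No regularity in $\varepsilon$ is required. Clearly $\cV_\ell(J)\subset\cV_{\ell+1}(J)$ and $e^{-au}\in\cV_1(\R)$.

\begin{lemma}\label{L2}
Let $v\in\cV_\ell(J)$, $w\in\cV_{\ell'}(J)$ and $c\in\R$. Then:
\begin{enumerate}[label=(\alph*)]
\item $cv\in\cV_\ell(J)$ and $v+w\in\cV_{\ell+\ell'}(J)$.
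\item $v'w-vw'\in\cV_{2(\ell+\ell')}(J)$.
\item If $U$ is a chain of length $\ell$ defined on $J$ and $a>0$, then $e^{-aU}/U'\in\cV_{2\ell+1}(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take chains $U_\varepsilon=\id+\varepsilon v_\varepsilon$ and $V_\varepsilon=\id+\varepsilon w_\varepsilon$ with $v_\varepsilon\to v$ and $w_\varepsilon\to w$. Since $U_\varepsilon^{-1}\to\id$ and $U_\varepsilon^{-1}=\id-\varepsilon\,v_\varepsilon\circ U_\varepsilon^{-1}$, we have $-v\in\cV_\ell(J)$. The identity and the chains $U_{c\varepsilon}$, $c>0$, and $U_\varepsilon\circ V_\varepsilon$ give the rest of $(a)$.

For $(b)$, Taylor's formula with integral remainder yields
\begin{align*}
U_\varepsilon\circ V_\varepsilon-V_\varepsilon\circ U_\varepsilon
&=\varepsilon(v_\varepsilon\circ V_\varepsilon-v_\varepsilon)-\varepsilon(w_\varepsilon\circ U_\varepsilon-w_\varepsilon)\\
&=\varepsilon^2\bigl(v'w-vw'+o(1)\bigr).
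\end{align*}
Composing on the right with $(V_\varepsilon\circ U_\varepsilon)^{-1}$, which tends to the identity, we obtain
\[
U_\varepsilon\circ V_\varepsilon\circ U_\varepsilon^{-1}\circ V_\varepsilon^{-1}=\id+\varepsilon^2\bigl(v'w-vw'+o(1)\bigr),
\]
and we take $\varepsilon^2$ as the new parameter.

For $(c)$, note that $U^{-1}\circ\phi_a^\varepsilon\circ U$ is the time $\varepsilon$ map of $\dot u=e^{-aU(u)}/U'(u)$.
\end{proof}

The next lemma multiplies the number of sign changes at a controlled cost in length. Computing products by commutators is a familiar device in complexity theory, see Ben-Or and Cleve \cite{BC}.

\begin{lemma}\label{L3}
Suppose that a polynomial $f$ of the form \eqref{sps} changes sign $N$ times on $(0,\infty)$, and that $v\in\cV_\ell(J)$ changes sign $N'$ times. Then there are an open interval $J'\subset J$ and a function $w\in\cV_{6kr^2t\ell}(J')$ that changes sign $NN'$ times.
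\end{lemma}

\begin{proof}
Let $0<z_0<\dots<z_N$ and $u_0<\dots<u_{N'}$ be points at which $f$ and $v$, respectively, alternate in sign. Multiplying $v$ by a constant, we can suppose that $|v(u_i)|>|\ln z_j|$ for all $i$ and $j$. Then in each interval $(u_{i-1},u_i)$ the function $e^v$ takes the values $z_0,\dots,z_N$ along a monotone sequence of points. Hence $f(e^v)$ changes sign $NN'$ times on $[u_0,u_{N'}]$. Let $J'\supset[u_0,u_{N'}]$ be an open interval with compact closure in $J$.

Let $\cE_L$ be the set of functions $h\in C^\infty(J')$ for which there are functions $h_a$, defined for all large real $a$, such that
\[
e^{-au}h_a\in\cV_L(J')\quad\text{and}\quad h_a\to h\text{ on }J'\text{ as }a\to\infty.
\]
These sets increase with $L$ and have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $ce^{\mu v}\in\cE_{2\ell+1}$ for all $c,\mu\in\R$.
\item If $g\in\cE_L$ and $h\in\cE_{L'}$, then $g+h\in\cE_{L+L'}$.
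\item If $g\in\cE_L$ and $h\in\cE_{L'}$, then $gh\in\cE_{2(L+L')}$.
\end{enumerate}

To prove (i), take chains $U_\varepsilon=\id+\varepsilon(-\mu v+o(1))$ of length $\ell$ and put $\varepsilon=1/a$. For large $a$ the chain $U_{1/a}$ is defined on $J'$. By Lemma~\ref{L2}$(a)$ and $(c)$,
\[
\frac{ce^{-aU_{1/a}}}{U_{1/a}'}=e^{-au}\bigl(ce^{\mu v}+o(1)\bigr)
\]
belongs to $\cV_{2\ell+1}(J')$.

Property (ii) follows from Lemma~\ref{L2}$(a)$.

For (iii), apply Lemma~\ref{L2}$(b)$ to $e^{-au/3}g_{a/3}$ and $e^{-2au/3}h_{2a/3}$, and multiply by $3/a$. We find that $\cV_{2(L+L')}(J')$ contains
\[
e^{-au}\Bigl(g_{a/3}h_{2a/3}+\frac3a\bigl(g_{a/3}'h_{2a/3}-g_{a/3}h_{2a/3}'\bigr)\Bigr)=e^{-au}\bigl(gh+o(1)\bigr).
\]

By (i) and (ii), each $f_{ij}(e^v)$ lies in $\cE_{3t\ell}$. By (iii) and induction on $d$, a product of $r\leqslant2^d$ elements of $\cE_L$ lies in $\cE_{2^drL}$, and we can take $2^d\leqslant2r$. Adding the $k$ products, we get $h=f(e^v)\in\cE_{6kr^2t\ell}$. For $a$ large enough, $w=e^{-au}h_a$ changes sign $NN'$ times.
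\end{proof}

\begin{proposition}\label{P3}
For each $q>0$ we have $\cL(n)\geqslant n^q$ for all $n$ large enough.
\end{proposition}

\begin{proof}
Fix an integer $C>4q+1$. Let $f$, $k$, $r$, $t$ be given by Theorem~\ref{Ttau} and put $\sigma=2krt\geqslant2$. Replacing $x$ by $-x$ if necessary, $f$ has at least $\sigma^C/2\geqslant\sigma^{C-1}$ distinct positive roots.

Add to $f$ a small constant, with the sign for which at least half of the positive roots of even order give two sign changes each. Every root of odd order still gives one. The new polynomial changes sign $\sigma^{C-1}$ times on $(0,\infty)$. It has the form \eqref{sps} with $k+1$ in place of $k$, and
\[
6(k+1)r^2t\leqslant3\sigma^2\leqslant\sigma^4.
\]

The function $v_0=e^{-u}-e^{-2u}\in\cV_2(\R)$ changes sign once. Applying Lemma~\ref{L3} $j$ times, we obtain an interval $J_j$ and a function $v_j\in\cV_{2\sigma^{4j}}(J_j)$ that changes sign $\sigma^{(C-1)j}$ times. Hence there is a chain $U$ of length $2\sigma^{4j}$ such that $U-\id$ changes sign that many times on a compact interval. By \eqref{chainword} and Proposition~\ref{P2},
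\[
\cL(27\sigma^{4j})\geqslant\cL(12\sigma^{4j}+15)\geqslant\sigma^{(C-1)j}.
\]
Given $n\geqslant27$, choose $j\geqslant0$ with $27\sigma^{4j}\leqslant n<27\sigma^{4j+4}$. Then
\[
\cL(n)\geqslant\Bigl(\frac{n}{27\sigma^4}\Bigr)^{(C-1)/4}.
\]
Since $\sigma$ does not depend on $n$ and $(C-1)/4>q$, the result follows.
\end{proof}

\section{Proof of the main theorems}\label{Sec4}

The key step is to insert a second vector field near a regular point of the line at infinity of the first. There the first vector field contributes a single monomial, whatever its dynamics in the finite plane.

\begin{proposition}\label{P4}
Let $X\in\cX^n$ and $Z=(A,B)\in\cX^{n+m}$, and suppose that $A-y^m$ and $B$ have degree less than $m$ in the variable $y$. Let $N_1\leqslant\pi_o(X)$ and $N_2\leqslant\pi_o(Z)$ be nonnegative integers. Then there is $Y\in\cX^{n+m}$, arbitrarily close to $X$, such that $\pi_o(Y)\geqslant N_1+N_2$.
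\end{proposition}

\begin{proof}
Write $X=(P,Q)$ and $d=n+m$. By persistence we can suppose that the coefficient of $x^n$ in $Q$ is nonzero. Dividing $X$ by this coefficient, and multiplying $Y$ by it at the end, we can suppose that it equals $1$.

On the half-plane $x>0$ we use the coordinates $u=y/x$, $z=1/x$. For a polynomial $R$ of degree at most $d$ put
\[
R^*(u,z)=z^dR(1/z,u/z).
\]
The map $R\mapsto R^*$ sends $x^iy^j$ to $u^jz^{d-i-j}$, so it is a linear isomorphism onto the polynomials of degree at most $d$ in $(u,z)$. After multiplication by $z^{d-1}>0$, a vector field $Y=(R,S)\in\cX^d$ becomes
\begin{equation}\label{chart}
\dot u=S^*-uR^*,\quad \dot z=-zR^*.
\end{equation}
For $X$ itself we have $P^*=z^m\hat P$ and $Q^*=z^m\hat Q$, where $\hat P$ and $\hat Q$ are polynomials and $\hat Q(0,0)=1$.

Let $0<\mu<1$, $\delta=\mu^{m+2}$ and $0<\varepsilon\leqslant\delta$. Introduce affine coordinates $(\xi,\eta)$ by
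\[
u=\delta\xi,\quad z=\varepsilon(1+\mu\eta),
\]
and define $Y=(R,S)\in\cX^d$ by
\begin{equation}\label{defY}
R^*=z^m\hat P-\frac{\mu}{\delta}(\varepsilon\mu)^mB(\xi,\eta),\quad S^*=z^m(\hat Q-1)+(\varepsilon\mu)^mA(\xi,\eta).
\end{equation}
We choose first $\mu$ and then $\varepsilon$.

In the coordinates $(\xi,\eta)$, after multiplication by the constant $\delta/(\varepsilon\mu)^m$, system \eqref{chart} reads
\begin{equation}\label{resc}
\begin{aligned}
\dot\xi&=A+\mu\xi B+\mu^{-m}(1+\mu\eta)^m\bigl(\hat Q-1-\delta\xi\hat P\bigr),\\
\dot\eta&=(1+\mu\eta)B-\mu(1+\mu\eta)^{m+1}\hat P.
\end{aligned}
\end{equation}
Here $A$ and $B$ are evaluated at $(\xi,\eta)$, while $\hat P$ and $\hat Q$ are evaluated at $(\delta\xi,\varepsilon(1+\mu\eta))$.

Let $\Delta$ be a compact disk of the $(\xi,\eta)$-plane with $N_2$ limit cycles of $Z$ of odd multiplicity in its interior. In the $C^1$ norm on $\Delta$ we have $\hat P=O(1)$ and $\hat Q-1=O(\delta)$, uniformly in $\varepsilon\in(0,\delta]$. Since $\mu^{-m}\delta=\mu^2$, system \eqref{resc} differs from $Z$ by $O(\mu)$ in this norm. Fix $\mu$ so small that $0<1+\mu\eta<2$ on $\Delta$ and that, for every $\varepsilon\in(0,\delta]$, system \eqref{resc} has $N_2$ limit cycles of odd multiplicity in $\Delta$. On $\Delta$ we have $0<z<2\varepsilon$. Therefore $Y$ has $N_2$ limit cycles of odd multiplicity in the half-plane $x>1/(2\varepsilon)$.

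Now let $\varepsilon\to0$, with $\mu$ and $\delta$ fixed. As polynomials in $(u,z)$,
\[
(\varepsilon\mu)^m\xi^i\eta^j=(\varepsilon\mu)^{m-j}(u/\delta)^i(z-\varepsilon)^j\to0\quad\text{if } j<m,
\]
while $(\varepsilon\mu)^m\eta^m\to z^m$. By the hypothesis on $A$ and $B$, it follows from \eqref{defY} that $R^*\to P^*$ and $S^*\to Q^*$. That is, $Y\to X$ in $\cX^d$. Hence for small $\varepsilon$ the vector field $Y$ also has $N_1$ limit cycles of odd multiplicity in a fixed disk of the $(x,y)$-plane, and this disk does not meet the half-plane $x>1/(2\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
Let $N_1\leqslant\cH(n)$ be a nonnegative integer. By Lemma~\ref{L1} there is $X\in\cX^n$ with $\pi_o(X)\geqslant N_1$.

$(a)$ Let $N_2\leqslant\cL(n+1)$ be a nonnegative integer. Lemma~\ref{L1} provides $Z=(y-F(x),-g(x))\in\cX^{n+1}$ with $\pi_o(Z)\geqslant N_2$. Proposition~\ref{P4} applies with $m=1$ and gives $\cH(n+1)\geqslant N_1+N_2$. Taking the supremum over $N_1$ and $N_2$ we get the first inequality. The second is Proposition~\ref{P1}.

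$(b)$ Let $N\leqslant\cH(m)$ be a nonnegative integer and take $Z_0\in\cX^m$ with $\pi_o(Z_0)\geqslant N$. Let $e_1\in\R^2$ be the vector formed by the coefficients of $y^m$ in the two components of $Z_0$, and let $e_2=(0,1)$. After a small perturbation, $e_1$ and $e_2$ are linearly independent. In the coordinates given by this basis, $Z_0=(A,B)$ with $A-y^m$ and $B$ of degree less than $m$ in $y$.

Let $k=1+\lfloor n/(m+1)\rfloor$. Choose $\rho>0$ such that $N$ limit cycles of $Z_0$ of odd multiplicity lie in the strip $|x|<\rho$, and let $T$ be $\rho$ times the Chebyshev polynomial of degree $k$. As in \cite{CL,EKM}, but in one variable only, consider the pullback
\[
Z=\bigl(A(T(x),y),\;T'(x)B(T(x),y)\bigr).
\]
The map $(x,y)\mapsto(T(x),y)$ sends each of $k$ disjoint vertical strips diffeomorphically onto $|x|<\rho$. On each of them it sends $Z$ to $Z_0$ times a nonvanishing function. Thus $\pi_o(Z)\geqslant kN$.

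The degree of $Z$ is at most $k(m+1)-1\leqslant n+m$, and $Z$ satisfies the hypothesis of Proposition~\ref{P4}. Hence $\cH(n+m)\geqslant N_1+kN$, and we take the supremum over $N_1$ and $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
By Theorem~\ref{Main1}$(a)$ and Proposition~\ref{P3},
\[
\cH(n+1)\geqslant\cH(n)+\cL(n+1)\geqslant\cH(n)+n^q
\]
for all $n$ large enough.
\end{proof}

\section{Final remarks}\label{Sec5}

Theorem~\ref{Ttau} enters only in Proposition~\ref{P3}. Independently of it, Theorem~\ref{Main1}$(a)$ turns every lower bound for Li\'enard systems into a recurrence for $\cH$. We give three examples.
\begin{enumerate}[label=(\roman*)]
\item Dumortier and Li \cite{DL} proved that $\cL(3)\geqslant5$. Hence $\cH(n+1)\geqslant\cH(n)+5$ for every $n\geqslant2$.
\item Han and Romanovski \cite{HR} found systems \eqref{Lie2} with $\deg F',\deg g\leqslant n$ and at least $(\frac12-o(1))\,n\log_2n$ limit cycles. Hence the gaps are at least this large.
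\item Liu, Qin and Sun \cite[Proposition 2.12 and Lemma 2.13]{LQS} constructed, for each $j\in\N$, a word of length less than $5.07\,(101+\sqrt{10593})^j$ with $367^j$ hyperbolic fixed points. By Proposition~\ref{P2}, $\cH(n+1)\geqslant\cH(n)+n^{1.11}$ for all large $n$.
\end{enumerate}

Proposition~\ref{P4} does not require $X$ to be extremal. Every $X\in\cX^n$ is a limit of vector fields of $\cX^{n+1}$ that have, outside any given disk, at least as many limit cycles as any prescribed Li\'enard system of degree $n+1$ with finitely many of them. Moreover, for $m=1$ the terms added in \eqref{defY} do not depend on $z$. So, if the coefficient of $x^n$ in $Q$ is nonzero, a homogeneous perturbation of degree $n+1$ suffices.

Finally, we have used Theorem~\ref{Ttau} only in its qualitative form. Thus Theorem~\ref{Main2} gives no explicit value of $n_q$, and it does not determine the true order of growth of the gaps.

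\end{document}
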